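\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rm}{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CP{\mathcal P}
\def\CU{\mathcal U}
\def\CN{\mathcal N}
\def\CS{\mathcal S}
\def\CL{\mathcal L}
\def\Vol{\operatorname{Vol}}
\def\vol{\operatorname{vol}}

\begin{document}

\title{Associative Submanifolds of Generic $G_2$ Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Akbulut and Salur showed that the moduli space of embedded associative submanifolds becomes smooth after a generic change of the $G_2$ structure which fixes the metric. We extend this to all closed immersed associatives, multiple covers included. The structure may be generic among those with a given metric, among the closed ones, or among the coclosed ones. We deduce that a generic structure has only finitely many associatives with bounded volume and total curvature $\int|A|^3$.

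We then show that both statements fail for torsion-free structures, even when the holonomy is all of $G_2$. There is a compact $7$-manifold such that, for an open set in its moduli space of holonomy $G_2$ metrics, most of its volume is foliated by obstructed associative tori.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

We study the closed associative submanifolds of a compact manifold $M^7$ with a generic $G_2$ structure $\varphi$. Their deformations are governed by a Dirac operator of index zero \cite{m}, \cite{as}, and an associative is called \emph{rigid} if this operator is invertible. By \cite[Theorem 6]{as}, embedded associatives are rigid when $\varphi$ is generic among the structures with a given metric. Gayet \cite{g} proved a version of this for closed structures, near a given embedded associative. For generic coclosed structures, Doan and Walpuski \cite[\S2.5]{dw} showed that somewhere injective associatives are rigid and embedded, and Bera \cite{be} excluded many conical singularities. These results leave out multiple covers, which cannot be ignored because embedded associatives may converge to them. Joyce \cite[\S2]{j3} conjectured that for a generic tamed coclosed structure all closed associatives are rigid, and that only finitely many have volume below a given bound.

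We first prove that, for a generic structure in any of these three classes, every closed immersed associative is rigid, and each of its components covers an embedded one (Theorem \ref{main}). This includes the rigidity part of Joyce's conjecture. To handle covers we use a Bochner estimate at a large value of a parameter, followed by analytic continuation. This device is due to Taubes \cite{t} and Gerig--Wendl \cite{gw} in the case of holomorphic curves.

Next we prove the finiteness part under a bound on the scale invariant integral $\int|A|^3$ of the second fundamental form (Theorem \ref{finite}). The point is that, under such a bound, curvature can blow up only if two sheets of the limit cross. We do not know how to remove this bound.

Finally we ask whether one can get transversality without creating torsion. The flat torus shows that one cannot when the holonomy is small. For holonomy $G_2$, the moduli space is finite dimensional and the usual proof is unavailable (see \cite[\S2.2]{g}, \cite[\S2.5]{j3}), but we know of no earlier counterexample. Theorem \ref{example} gives one: a four dimensional family of associative tori which survives \emph{every} small deformation of a holonomy $G_2$ metric. It lives in a generalized Kummer manifold with an involution $\sigma$ that satisfies $\sigma^*\varphi=-\varphi$ and acts by $-1$ on all of $H^3$. The second property forces $\sigma$ to persist under deformation, and the $\sigma$-invariant deformation problem of the tori has index four.

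\section{Preliminaries}

General references are \cite{hl} and \cite{j2}. On $\R^7=\R^3\oplus\R^4$ let
$$\omega_1=e^{45}+e^{67},\qquad \omega_2=e^{46}-e^{57},\qquad \omega_3=-e^{47}-e^{56},$$
\begin{equation}\label{forms}
\varphi_0=e^{123}+\sum e^i\wedge\omega_i,\qquad
*\varphi_0=e^{4567}+e^{23}\wedge\omega_1+e^{31}\wedge\omega_2+e^{12}\wedge\omega_3 .
\end{equation}
Let $M$ be a closed oriented $7$-manifold. A \emph{$G_2$ structure} is a $3$-form $\varphi$ which equals $\varphi_0$ in some oriented frame at each point. It determines a metric $g_\varphi$, a cross product $\times$, and a $4$-form $\psi=*\varphi$, and $\psi$ in turn determines $\varphi$. It is \emph{torsion-free} if $d\varphi=0=d\psi$.

An oriented $3$-plane with orthonormal basis $e_1,e_2,e_3$ has $\varphi(e_1,e_2,e_3)\le1$, and is \emph{associative} if equality holds. Up to orientation this is equivalent to $\psi(e_1,e_2,e_3,\cdot)=0$. Such a basis extends to a frame in which \eqref{forms} holds, with $e_4$ any given unit normal. The maps $e_i\times$ define a Clifford multiplication on the normal space.

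\begin{Def}\label{classes}
Throughout, $\CP$ is one of the following spaces of $G_2$ structures on $M$, with the $C^\infty$ topology. In each case we name a way of moving $\varphi\in\CP$ to $\varphi[\xi]\in\CP$, for small $\xi$.
\begin{itemize}
\item[(I)] The structures with a given metric. Here $\xi$ is a section of $so(TM)$, and $\varphi[\xi]=(e^{\xi})^*\varphi$.
\item[(II)] The structures with $d\varphi=0$. Here $\xi\in\Omega^2(M)$, and $\varphi[\xi]=\varphi+d\xi$.
\item[(III)] The structures with $d\psi=0$. Here $\xi\in\Omega^3(M)$, and $\varphi[\xi]$ is the structure with $4$-form $\psi+d\xi$.
\end{itemize}
In (II) and (III) one may also fix the class $[\varphi]$, respectively $[\psi]$. All of these spaces are separable and completely metrizable. \emph{Generic} means outside a meager subset.
\end{Def}

The tamed structures of \cite{j3} form an open subset of (III).

\section{Associative Submanifolds}

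An immersion $f:Y^3\to M$ is \emph{associative} if its tangent planes are. We identify immersions which differ by a reparametrization, and $Y$ is closed unless we say otherwise.

Since $\Vol-\int\varphi$ is nonnegative and vanishes on associatives, the first variations of its two terms agree there. So the mean curvature is given by $\langle H,\eta\rangle=-d\varphi(\eta,e_1,e_2,e_3)$, which is a smooth function of the tangent plane. Embed $M$ isometrically in some $\R^N$. When an associative is written locally as the graph of a function $u$ over a $3$-plane in $\R^N$, it follows that
\begin{equation}\label{graph}
g^{ij}(\nabla u)\,\partial_i\partial_j u=b(y,u,\nabla u),
\end{equation}
where $g_{ij}$ is the induced metric and $b$ is smooth. Dilation by $1/\rho$ replaces the right side by $\rho\, b(\rho y,\rho u,\nabla u)$.

\begin{Def}
An immersion $f$ is \emph{simple} if distinct points of $Y$ give distinct germs of submanifolds of $M$. We write $Y^*$ for the open set of points $p$ with $f^{-1}f(p)=\{p\}$.
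\end{Def}

\begin{Lem}\label{simple}
Every associative immersion is a finite cover of a simple one. For a simple immersion, $Y^*$ is dense.
\end{Lem}

\begin{proof}
Write $p\sim q$ if $p$ and $q$ give the same germ. Suppose that $p_n\sim q_n$, $p_n\to p$ and $q_n\to q$. The sheets through $p$ and $q$ are then tangent, so they are graphs $u,u'$ over one ball, and they agree on an open subset. By \eqref{graph},
$$|g^{ij}(\nabla u)\partial_i\partial_j(u-u')|\le C\big(|u-u'|+|\nabla(u-u')|\big).$$
By unique continuation \cite{aro}, $u=u'$. Thus $\sim$ is a closed relation. The map $Y\to Y/\!\sim$ is open and locally injective. So the quotient is a closed manifold, covered by $Y$, on which $f$ induces a simple immersion.

Suppose $Y\setminus Y^*$ contains a small closed disc $U$. Then $f(U)$ is covered by the images of finitely many closed discs disjoint from $U$. One of these images contains an open piece of $f(U)$, so $f$ is not simple.
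\end{proof}

\subsection{Dirac operator}

Let $f$ be associative for $\varphi$, with normal bundle $\nu$. Nearby immersions are graphs $f_v=\exp_f(v)$, where $v$ is a small section of $\nu$. For $\varphi'$ near $\varphi$, with $4$-form $\psi'$, define a section $F(\varphi',v)$ of $\nu$ by
\begin{equation}\label{F}
\langle F(\varphi',v),\eta\rangle=\psi'\big(df_v(e_1),df_v(e_2),df_v(e_3),(d\exp)_v\eta\big),\qquad \eta\in\nu .
\end{equation}
Here the metric and the exponential map are those of $\varphi$. Then $f_v$ is associative for $\varphi'$ exactly when $F(\varphi',v)=0$. We regard $F(\varphi',\cdot)$ as a smooth map between the Sobolev spaces $H^4(\nu)\subset C^{2,1/2}(\nu)$ and $H^3(\nu)$. Its zeros are smooth by \eqref{graph}. Its derivative $D=\partial_vF(\varphi,0)$ is the Dirac operator (\cite{m}, \cite{as}, \cite{g})
\begin{equation}\label{D}
\langle Dv,\eta\rangle=\sum\langle e_i\times\nabla_{e_i}v,\eta\rangle+(\nabla_v\psi)(e_1,e_2,e_3,\eta).
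\end{equation}
It is self-adjoint up to a term of order zero, so it has index zero.

\begin{Def}
The immersion $f$ is \emph{rigid} if $D$ is invertible, and \emph{obstructed} otherwise.
\end{Def}

A rigid immersion is isolated. At any other zero of $F$, the operator $\partial_vF$ is the Dirac operator of $f_v$, up to bundle isomorphisms. If $\pi$ is a covering map, the Dirac operator of $f\circ\pi$ is $\pi^*D$.

\section{Deformations}

We need to know how $F$ and $D$ change when $\varphi$ moves inside $\CP$.

\begin{Lem}\label{perturb}
Let $f$ be associative for $\varphi\in\CP$.
\begin{itemize}
\item[(a)] For each $s\in C^\infty_c(Y^*,\nu)$ there is a $\xi$ with $\frac{d}{dt}F(\varphi[t\xi],0)|_{t=0}=s$.
\item[(b)] Suppose $f$ is an embedding. Let $V$ be the identity of $\nu$ in cases \emph{(I)} and \emph{(III)}, and any traceless endomorphism of $\nu$ in case \emph{(II)}. There is a $\xi$ such that, for small $t$, $f$ is associative for $\varphi[t\xi]$ and has Dirac operator $D+tV$.
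\end{itemize}
\end{Lem}

\begin{proof}
We work in a thin tube around $f(Y^*)$, with normal coordinate $w$, and cut off $\xi$ in the normal direction. In (a) the tube is taken over a neighborhood of the support of $s$, and misses the rest of $f(Y)$. Put $u=s$, $k=0$ in (a), and $u=Vw$, $k=1$ in (b). We find $\xi$ such that the first variation of $\psi$ satisfies
\begin{equation}\label{goal}
\dot\psi(e_1,e_2,e_3,\eta)=\langle u,\eta\rangle+O(|w|^{k+1})
\end{equation}
for normal vectors $\eta$.

In case (I), let $\xi$ be the skew endomorphism which interchanges $TY$ and $\nu$ and has $\xi(e_i)=-\frac13e_i\times u$. By \eqref{forms} the left side of \eqref{goal} is $\sum\langle e_i\times\xi(e_i),\eta\rangle=\langle u,\eta\rangle$ to leading order.

In case (III), take $\xi=-\langle s,w\rangle\vol_Y$ in (a), and $\xi=-\frac12|w|^2\vol_Y$ in (b).

In case (II), the form $u\lrcorner\vol_\nu$ is closed on each fiber of $\nu$, because $u$ is divergence free there. It is homogeneous of degree $k+3$. By Cartan's formula,
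$$\xi=-\frac{2}{k+3}\;w\lrcorner(u\lrcorner\vol_\nu)\quad\text{has}\quad d\xi=-2\,u\lrcorner\vol_\nu+O(|w|^{k+1}).$$
By \cite[Proposition 10.3.5]{j2} we have $\dot\psi=*(\frac43\pi_1+\pi_7-\pi_{27})\dot\varphi$. Here $\pi_1$ and $\pi_7$ are the projections to $\R\varphi$ and $\{X\lrcorner\psi\}$, and $\pi_{27}$ is the projection to their complement. Take $u=e_4$, so that $u\lrcorner\vol_\nu=e^{567}$. This form has $\pi_1=0$ and $\pi_7=\frac14e_4\lrcorner\psi$, so it contributes $*(\frac12e_4\lrcorner\psi-e^{567})$ to $\dot\psi$. The only term here that contains $e^{123}$ is $-\frac12e^{1234}$. This gives \eqref{goal}.

Now (a) is \eqref{goal} at $w=0$. In (b), the $4$-form of $\varphi[t\xi]$ agrees with $\psi$ at all points of $Y$, and the first derivative of their difference along $Y$ is exactly $t\nabla\dot\psi$. So $f$ stays associative, and differentiating \eqref{F} gives $D+tV$.
\end{proof}

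One choice of $V$ works for all covers.

\begin{Lem}\label{bochner}
In Lemma \ref{perturb}\emph{(b)} we can choose $V$ so that, for every finite cover $\pi:\tilde Y\to Y$, the operator $\pi^*(D+tV)$ is invertible for all $t$ outside a discrete subset of $\C$.
\end{Lem}

\begin{proof}
In cases (I) and (III) let $K=iV$, acting on $\nu\otimes\C$. In case (II), consider the skew endomorphisms of $\nu$ that commute with Clifford multiplication. They form an oriented bundle with fiber $sp(1)=\R^3$. Its Euler class is $2$-torsion and $H^3(Y;\Z)$ is free, so it has a nowhere zero section. After normalizing we get a traceless $V$ with $V^2=-1$, and we let $K=V$.

In all cases $K$ is skew-adjoint and unitary, and commutes with the symbol of $D$. Let $D_0=\frac12(D+D^*)$. Then $D-D_0$ and $[D_0,K]$ have order zero. On $\tilde Y$, for $\lambda>0$,
$$\|(D_0+\lambda K)v\|^2=\|D_0v\|^2+\lambda^2\|v\|^2+\lambda\langle[D_0,K]v,v\rangle\ge(\lambda^2-C\lambda)\|v\|^2 .$$
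So $\pi^*(D+\lambda K)$ is injective for large $\lambda$. Thus $\pi^*(D+tV)$ is a holomorphic family of Fredholm operators of index zero, invertible for some $t\in\C$. The analytic Fredholm theorem finishes the proof.
\end{proof}

\section{Transversality}

We begin with simple immersions. In case (III) the next statement is in \cite{dw}, and the argument is the usual one.

\begin{Prop}\label{simplegeneric}
For generic $\varphi\in\CP$, every simple associative immersion, connected or not, is a rigid embedding.
\end{Prop}

\begin{proof}
Let $f$ be simple and associative for $\varphi$, and let $p\ne q$ be points of $Y$. We claim that
\begin{equation}\label{onto}
\begin{aligned}
H^4(\nu)\times C_c^\infty(Y^*,\nu)&\to H^3(\nu)\times\nu_p\times\nu_q,\\
(v,s)&\mapsto(Dv+s,\,v(p),\,v(q))
\end{aligned}
\end{equation}
is onto. Its range is closed and of finite codimension. An annihilator of the range consists of a distribution $u$ vanishing on $Y^*$ and two vectors $a,a'$, with $D^*u=a\delta_p+a'\delta_q$. Away from $p$ and $q$ the distribution $u$ is smooth, hence zero by Lemma \ref{simple}. If $u$ were nonzero, of order $m$ at $p$ or $q$, then by ellipticity $D^*u$ would have order $m+1$ there. So $u$, $a$ and $a'$ vanish, which proves the claim.

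By Lemma \ref{perturb}(a) there is therefore a finite dimensional space $\Xi$ of perturbations such that
$$\Phi_1(\xi,v)=F(\varphi'[\xi],v)$$
is a submersion for $\varphi'$ in a neighborhood $\CU$ of $\varphi$, for small $\xi\in\Xi$, and for $v$ near a small closed ball $\CN\subset H^4(\nu)$. If $f(p)=f(q)$, the same holds for the $C^1$ map
$$\Phi_2(\xi,v,p',q')=\big(F(\varphi'[\xi],v),\;f_v(p')-f_v(q')\big).$$
Here $p',q'$ lie near small closed discs around $p,q$, and the difference is taken in a chart.

Let $\mathcal B_1$ be the set of $\varphi'\in\CU$ for which some $f_v$ with $v\in\CN$ is associative and obstructed. Let $\mathcal B_2$ be the set for which some such $f_v$ is associative and has a double point in these discs. Both sets are closed in $\CU$, by compactness of $\CN$ in $C^2$ and elliptic regularity.

Now fix $\varphi'$. The set $\Phi_1^{-1}(0)$ is a smooth manifold of dimension $\dim\Xi$, and $\varphi'[\xi]\notin\mathcal B_1$ for each regular value $\xi$ of its projection to $\Xi$. The set $\Phi_2^{-1}(0)$ is a $C^1$ manifold of dimension $\dim\Xi+6-7$, so its projection to $\Xi$ has measure zero. With Sard's theorem this shows that $\mathcal B_1$ and $\mathcal B_2$ are nowhere dense.

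There are countably many closed $3$-manifolds $Y$. For each of them, the space of pairs $(\varphi,f)$ as above is second countable, and so is the space of $(\varphi,f,p,q)$ with $f(p)=f(q)$. Hence countably many of the sets $\mathcal B_1,\mathcal B_2$ contain all structures for which the proposition fails.
\end{proof}

\begin{Thm}\label{main}
Let $\CP$ be any of the spaces in Definition \ref{classes}. For generic $\varphi\in\CP$:
\begin{itemize}
\item[(a)] every associative immersion of a closed $3$-manifold is rigid;
\item[(b)] every connected one is a finite cover of an embedded associative, and two connected embedded associatives are either equal or disjoint.
\end{itemize}
\end{Thm}

\begin{proof}
Part (b) follows from Lemma \ref{simple} and Proposition \ref{simplegeneric}, applied also to disjoint unions. For (a) it remains to treat covers of rigid embeddings.

Let $f:Y\to M$ be a rigid embedding for $\varphi$. By the implicit function theorem there are neighborhoods $\CU$ of $\varphi$ and $\CN$ of $0\in H^4(\nu)$ with the following property. For each $\varphi'\in\CU$ there is exactly one associative $f_{\varphi'}=f_v$ with $v\in\CN$; it is an embedding, and depends continuously on $\varphi'$.

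Given a finite cover $\pi$ of $Y$, let $\mathcal B_\pi$ be the set of $\varphi'\in\CU$ for which $f_{\varphi'}\circ\pi$ is obstructed. It is closed in $\CU$. Apply Lemmas \ref{perturb}(b) and \ref{bochner} to $\varphi'$ and $f_{\varphi'}$. By uniqueness $f_{\varphi'[t\xi]}=f_{\varphi'}$, and so $\varphi'[t\xi]\notin\mathcal B_\pi$ for small $t\neq0$. Hence $\mathcal B_\pi$ is nowhere dense. Each $Y$ has countably many finite covers, and as before countably many pairs $(\CU,\CN)$ account for all rigid embeddings.
\end{proof}

\section{Finiteness}

In this section $\varphi$ is any fixed $G_2$ structure. We view immersed associatives $\Sigma$ as lying in $\R^N$, and $A$ denotes their second fundamental form there. It differs from the one in $M$ by a bounded term, so the choice affects only the constant in the condition
\begin{equation}\label{bound}
\Vol(\Sigma)+\int_\Sigma|A|^3\le\Lambda .
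\end{equation}
Our blow-up analysis follows the pattern for minimal submanifolds of finite total curvature (c.f. \cite{an}). We use three standard facts.

\begin{itemize}
\item[(i)] The mean curvature is bounded. So by monotonicity \cite{al}, a closed $\Sigma$ satisfying \eqref{bound} has $\Vol(\Sigma\cap B_s(x))\le Cs^3$ for all $x$ and $s$.
\item[(ii)] Proper immersions with local bounds on volume and on $|A|$ subconverge to a proper immersion \cite{br}. By \eqref{graph} the convergence is smooth. In the closed case the immersions are eventually normal graphs over the limit.
\item[(iii)] For each $\epsilon>0$ there is a $\delta>0$ such that, if $s\le\delta$ and $\int_{\Sigma\cap B_s(x)}|A|^3\le\delta$, then $s|A|(x)\le\epsilon$.
\end{itemize}
To see (iii), suppose $s|A|(x)>\epsilon$, maximize $(s-|y-x|)|A|(y)$, and dilate so that $|A|(y)=1$. Then $|A|\le2$ on $B_{\epsilon/2}(y)$. Schauder estimates for \eqref{graph} bound $\nabla A$ near $y$, and so the integral is at least some $c(\epsilon)>0$.

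Consequently a sequence satisfying \eqref{bound} subconverges smoothly away from a finite set. The same is true after dilating by factors tending to infinity about points $x_n\to p$. In that case the limit is associative in $(T_pM,\varphi_p)=(\R^7,\varphi_0)$.

The next lemma says that tangent planes do not turn along a neck. The origin is any point of $\R^N$.

\begin{Lem}\label{neck}
There are $\epsilon\in(0,\frac12)$ and $C$ with the following property. Let $\Sigma$ be a closed associative with $|x||A|\le\epsilon$ on the shell $r\le|x|\le R$, where $R\le\epsilon$. Then on this shell
\begin{equation}\label{decay}
|x||A|\le h(|x|),\qquad\text{where } h(s)=(r/s)^{7/4}+(s/R)^{1/2}.
\end{equation}
Moreover, if $x\in\Sigma$ and $r\le|x|\le R'\le R$, there is an $x'\in\Sigma$ with $|x'|=R'$ and
\begin{equation}\label{tilt}
|T_x\Sigma-T_{x'}\Sigma|\le C\big((r/|x|)^{7/4}+(R'/R)^{1/2}\big).
\end{equation}
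\end{Lem}

\begin{proof}
Suppose \eqref{decay} fails for a sequence with $\epsilon=1/n$. Let $y_n$ maximize $|x||A|/h(|x|)$, and put $\rho_n=|y_n|$ and $m_n=\rho_n|A|(y_n)$. Then $h(\rho_n)<m_n\le1/n$. Hence
$$r_n/\rho_n\to0,\qquad R_n/\rho_n\to\infty,\qquad \rho_n/m_n\le(\rho_nR_n)^{1/2}\to0 .$$
After dilating by $1/\rho_n$ we have $|A|(y_n)=m_n$ and $|A|\le m_n(|x|^{-11/4}+|x|^{-1/2})$.

The affine tangent planes at $y_n$ subconverge to a plane $\Pi$. The set $\Pi\setminus\{0\}$ is exhausted by simply connected compact sets. So the sheet through $y_n$ is the graph of a function $u_n$ over its tangent plane, on domains which exhaust $\Pi\setminus\{0\}$. The functions $u_n/m_n$ are locally bounded in $C^2$, and satisfy \eqref{graph} with a right side of size $\rho_n/m_n$. By Schauder estimates they subconverge in $C^2_{loc}$ to a harmonic function $u$ on $\Pi\setminus\{0\}$ with
$$\nabla^2u\not\equiv0,\qquad|\nabla^2u|\le|x|^{-11/4}+|x|^{-1/2}.$$
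If $0\notin\Pi$ this contradicts Liouville's theorem. If $0\in\Pi$, expand $u$ in spherical harmonics. The Hessian of each term which is not affine is homogeneous of degree at least $0$ or at most $-3$. The bound excludes both, which is again a contradiction.

For \eqref{tilt}, take a unit speed geodesic $\gamma$ of $\Sigma$ starting at $x$, with $(|\gamma|^2)'(0)\ge0$. In the shell, $(|\gamma|^2)''\ge2-2|\gamma||A|\ge1$. So $|\gamma|$ increases, and $|\gamma(t)|\ge(|x|+t)/2$. Let $x'$ be the point where $|\gamma|$ reaches $R'$. By \eqref{decay}, the tangent plane turns along the way by at most $C\int_{|x|}^{2R'}h(s)\,ds/s$.
\end{proof}

We took the exponent $7/4$ larger than $3/2$ for the sake of the following lemma. It uses the calibration, and is false for minimal submanifolds in general, as the catenoid shows.

\begin{Lem}\label{flat}
Let $\Sigma$ be a properly immersed associative in the complement of a finite subset of $(\R^7,\varphi_0)$, with $\Vol(\Sigma\cap B_s(x))\le Cs^3$ for all $x$ and $s$. Suppose that $|T_x\Sigma-P|\le C|x|^{-7/4}$ for large $|x|$, where $P$ is an associative plane. Then $T_x\Sigma=P$ everywhere.
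\end{Lem}

\begin{proof}
Use coordinates $(y,w)\in P\times P^\perp$ in which \eqref{forms} holds. Choose $L$ so that $\Sigma$ has no punctures, and has slope at most $1$ over $P$, where $|x|\ge L$. Paths in $\{|y|>L\}\subset P$ then lift to $\Sigma$. So the part of $\Sigma$ over this simply connected set is a union of graphs $u_j$. By the volume bound there are finitely many. Since $|\nabla u_j|\le C|y|^{-7/4}$, there are constants $c_j$ with $|u_j-c_j|\le C|y|^{-3/4}$.

For $R>L$ the set $\Sigma_R=\Sigma\cap\{|y|\le R\}$ is bounded. Indeed, a point of it with $|w|>L+R$ is joined to one of the graphs over $|y|=R$ by the lift of a radial segment. The volume bound lets us ignore the punctures in Stokes' theorem, and we get
$$\int_{\Sigma_R}(\vol_\Sigma-dy^{123})=\int_{\Sigma_R}\sum dy^i\wedge\omega_i=-\frac12\int_{\partial\Sigma_R}\sum dy^i\wedge(w\lrcorner\omega_i).$$
On the $j$-th boundary sphere we may replace $w$ by $w-c_j$, since this changes the integrand by an exact form. So the right side is $O(R^2R^{-3/4}R^{-7/4})$, which tends to zero. The integrand on the left is nonnegative, and vanishes only where $T_x\Sigma=P$.
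\end{proof}

\begin{Prop}\label{compact}
A sequence $\Sigma_n$ of closed immersed associatives satisfying \eqref{bound} subconverges, smoothly away from a finite set, to a closed immersed associative $\Sigma$. If $\max_{\Sigma_n}|A|\to\infty$, then two sheets of $\Sigma$ pass through one point with different tangent planes.
\end{Prop}

\begin{proof}
We first extend the limit across a point of the finite set, which we take as the origin. Since $\int_\Sigma|A|^3$ is finite, (iii) gives $|x||A|\to0$ as $x\to0$. So dilations of $\Sigma$ subconverge, smoothly away from $0$, to totally geodesic limits. These are cones by monotonicity, and hence finite unions of punctured planes. It follows that $\Sigma$ meets each small sphere transversally, in finitely many $2$-spheres, each close to an equator. So near $0$ it is a finite union of punctured balls, each of density one. By Allard's theorem \cite{al} and \eqref{graph}, each of them extends smoothly.

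Now let $|A|$ attain its maximum $1/r_n\to\infty$ at $x_n\in\Sigma_n$, with $x_n\to p$. Suppose that all sheets of $\Sigma$ through $p$ have the same tangent plane $P$. Translate $x_n$ to the origin, and take $\epsilon$ from Lemma \ref{neck}.

By (iii) and \eqref{bound}, the inequality $|x||A|\le\epsilon$ fails on only a bounded number of dyadic shells. After passing to a subsequence we can group these into finitely many scales. That is, there are numbers $1=s_n^0,s_n^1,\dots,s_n^m=r_n$ with $s_n^{j+1}/s_n^j\to0$, and a constant $L\ge1/\epsilon$, such that
$$|x||A|\le\epsilon\quad\text{on}\quad Ls_n^{j+1}\le|x|\le s_n^j/L .$$
Let $\Sigma^j$ be a limit of $\Sigma_n/s_n^j$, and let $\theta_j(\kappa)$ be the supremum of $|T_x\Sigma^j-P|$ over $|x|=\kappa$. By assumption $\theta_0(\kappa)\to0$ as $\kappa\to0$.

Suppose that $\theta_j(\kappa)\to0$ as $\kappa\to0$, for some $j<m$. Apply \eqref{tilt} to the $j$-th shell above, with $R'=\kappa s_n^j$, and let $n\to\infty$. For $x\in\Sigma^{j+1}$ with $|x|>L$ we get
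$$|T_x\Sigma^{j+1}-P|\le C|x|^{-7/4}+C\kappa^{1/2}+\theta_j(\kappa).$$
Let $\kappa\to0$. By Lemma \ref{flat} all tangent planes of $\Sigma^{j+1}$ equal $P$, and in particular $\theta_{j+1}=0$.

By induction $\Sigma^m$ is totally geodesic. But $\Sigma_n/r_n$ has $|A|\le1$, so it converges smoothly everywhere, and its limit has $|A|=1$ at the origin. This is a contradiction.
\end{proof}

\begin{Thm}\label{finite}
Let $\CP$ be any of the spaces in Definition \ref{classes}. For generic $\varphi\in\CP$ and every $\Lambda$, only finitely many closed immersed associatives satisfy $\Vol+\int|A|^3\le\Lambda$.
\end{Thm}

\begin{proof}
Take $\varphi$ as in Theorem \ref{main}, and suppose there is an infinite sequence of distinct ones. By Theorem \ref{main}(b), sheets of a closed associative which pass through one point have the same tangent plane. So $|A|$ is uniformly bounded, by Proposition \ref{compact}. By (ii), a subsequence consists of normal graphs converging to a closed associative immersion, which may be a multiple cover. By Theorem \ref{main}(a) this immersion is isolated, a contradiction.
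\end{proof}

\begin{Rm}
For closed or tamed structures the volume is bounded in terms of the homology class. To drop the bound on $\int|A|^3$ one would have to exclude singular limits, for which see \cite{be}, and branched multiple covers, for which see \cite{dw}.
\end{Rm}

\section{Associative Tori in a Manifold with Holonomy $G_2$}

We now show that Theorems \ref{main}(a) and \ref{finite} have no torsion-free analogue.

\subsection{Invariant tori}

Let $Y=\R^3/2\Z^3$, let $B\subset\R^4$ be a ball, and give $Y\times B$ the structure $\varphi_0$. The involution $\tau(x,w)=(-x,w)$ satisfies $\tau^*\varphi_0=-\varphi_0$. The associative tori $Y\times\{w\}$ are obstructed, but they survive any perturbation which respects $\tau$.

\begin{Lem}\label{tori}
Let $B'$ be a smaller concentric ball. Suppose that $\varphi$ is sufficiently $C^\infty$-close to $\varphi_0$, and that $\tau^*\varphi=-\varphi$. Then there is an embedding $Y\times B'\to Y\times B$ which takes each $Y\times\{w\}$ to a $\varphi$-associative torus with $\dim\ker D=4$. It tends to the inclusion in $C^1$ as $\varphi\to\varphi_0$.
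\end{Lem}

\begin{proof}
For $v:Y\to B$ let $f_v(x)=(x,v(x))$, and define $F(\varphi,v):Y\to\R^4$ by \eqref{F}. The map $\tau$ is an orientation reversing isometry of $g_\varphi$, so $\tau^*\psi=\psi$. If $v$ is even, then $\tau f_v(x)=f_v(-x)$. Thus $\tau_*$ takes $\partial_if_v(x)$ to $-\partial_if_v(-x)$ and fixes vectors in $\R^4$. Hence $F(\varphi,v)$ is odd.

Write $v=w+u$, where $w\in\overline{B'}$ is constant and $u\in H^4$ is even with mean zero. At $\varphi=\varphi_0$ and $u=0$ we have $F=0$ for all $w$, and $\partial_uF=\sum e_i\times\partial_i$. By Fourier series this operator is an isomorphism from the even $H^4$ functions with mean zero onto the odd $H^3$ functions. The implicit function theorem gives solutions $u=u_w$ of $F(\varphi,w+u)=0$. They are smooth in $w$, and both $u_w$ and $\partial_wu_w$ tend to zero uniformly as $\varphi\to\varphi_0$.

The required embedding is $(x,w)\mapsto(x,w+u_w(x))$. Its derivatives in $w$ give four independent elements of $\ker D$. The flat operator has a four dimensional kernel, so by semicontinuity there are no more.
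\end{proof}

Involutions which reverse $\varphi$ were used by Joyce \cite[\S4.2]{j1} to produce coassociative fixed sets. In general such a symmetry is lost when the metric is deformed. The following condition prevents this.

We use the local description of the moduli space of torsion-free structures modulo diffeomorphisms isotopic to the identity \cite[\S10.4]{j2}. Given a torsion-free $\varphi$, let $\CS$ be the set of nearby torsion-free $\varphi'$ such that $\varphi'-\varphi$ is $L^2$-orthogonal to all Lie derivatives of $\varphi$. Then $\CS$ is a smooth finite dimensional family which maps onto a neighborhood of $\varphi$ in the moduli space, and $\varphi'\mapsto[\varphi']\in H^3(M;\R)$ is injective on $\CS$.

\begin{Lem}\label{persist}
Let $\varphi$ be torsion-free. Let $\sigma$ be an involution of $M$ which satisfies $\sigma^*\varphi=-\varphi$ and acts by $-1$ on $H^3(M;\R)$. Then $\sigma^*\varphi'=-\varphi'$ for all $\varphi'\in\CS$ near $\varphi$.
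\end{Lem}

\begin{proof}
Since $\sigma$ is an isometry of $g_\varphi$, the form $-\sigma^*\varphi'$ also lies in $\CS$. It has the same class as $\varphi'$.
\end{proof}

\subsection{The manifold}

Let $\CL=\{m+ni: m,n\in\Z,\ m+n\text{ even}\}$ and $E=\C/\CL$. On $T^7=E^3\times\R/\Z$, with coordinates $(z_1,z_2,z_3,\theta)$, take the flat $G_2$ structure
$$\varphi_{\rm flat}=\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3)+d\theta\wedge\frac i2\sum dz_j\wedge d\bar z_j .$$
Since $2\in\CL$, the following are commuting involutions of $T^7$:
\begin{equation}\label{group}
\begin{aligned}
\alpha&=(\bar z_1,\ \bar z_2,\ \bar z_3,\ -\theta), &\qquad \beta&=(z_1+1,\ 1-z_2,\ -z_3,\ \theta),\\
\sigma&=(-z_1,\ -z_2,\ -z_3,\ -\theta), & \gamma&=(-z_1,\ z_2+1,\ 1-z_3,\ \theta).
\end{aligned}
\end{equation}
The group $\Gamma=\langle\alpha,\beta,\gamma\rangle\cong\Z_2^3$ preserves $\varphi_{\rm flat}$, and $\sigma$ reverses it.

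Each of $\beta$, $\gamma$, $\beta\gamma$ translates one factor $E$ by $1\notin\CL$, so it has no fixed points. Each of $\alpha$, $\alpha\beta$, $\alpha\gamma$, $\alpha\beta\gamma$ acts on every factor $E$ by one of the maps $\bar z$, $\bar z+1$, $-\bar z$, $1-\bar z$. The fixed sets of these four maps are
$$\operatorname{Im}z\in\Z,\qquad\operatorname{Im}z\in\tfrac12+\Z,\qquad\operatorname{Re}z\in\Z,\qquad\operatorname{Re}z\in\tfrac12+\Z .$$
Each is a \emph{single} circle in $E$; this is the reason for our choice of $\CL$. So each of the four elements fixes two $3$-tori, one at $\theta=0$ and one at $\theta=\frac12$. The eight tori $Z$ obtained in this way are disjoint, because $\langle\beta,\gamma\rangle$ acts freely. Each is preserved by $\Gamma$ and $\sigma$, because the maps \eqref{group} commute and preserve both values of $\theta$.

A neighborhood of $Z$ is a product $Z\times B^4$, on which $\varphi_{\rm flat}$ has the form \eqref{forms}, with $e^1,e^2,e^3$ along the three circles of $Z$. Each element of $\Gamma$ acts linearly on $B^4$, and multiplies $e^i$ and $\omega_i$ by the same sign. The element which fixes $Z$ acts on $B^4$ by $-1$, and so does $\sigma$.

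Let $X\to\R^4/\pm1$ be the blow-up for the complex structure defined by $\omega_1$. Elements of $\Gamma$ act holomorphically or antiholomorphically, so they lift to $X$, while $\sigma$ acts on $X$ trivially. We resolve $T^7/\Gamma$ by replacing each piece $(Z\times B^4/\pm1)/\langle\beta,\gamma\rangle$ with the corresponding piece of $(Z\times X)/\langle\beta,\gamma\rangle$. This gives a closed manifold $M$ with an involution $\sigma$.

\begin{Lem}\label{topology}
The group $\pi_1(M)$ is finite, and $\sigma$ acts by $-1$ on $H^3(M;\R)$.
\end{Lem}

\begin{proof}
Since $X$ is simply connected, $\pi_1(M)=\pi_1(T^7/\Gamma)$. By \cite{arm} this is the quotient of the crystallographic group covering $\Gamma$ by the normal subgroup generated by the elements with fixed points. If $R$ is the linear part of such an element and $\ell$ is a lattice vector, this subgroup contains the translation $(1-R)\ell$. The linear parts of $\alpha$, $\alpha\beta$, $\alpha\gamma$ have no common nonzero fixed vector. So these translations span a sublattice of finite index, and $\pi_1(M)$ is finite.

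Let $W\subset M$ be the union of the eight resolved pieces, and consider the exact sequence
$$H^3(M,W)\to H^3(M)\to H^3(W).$$
Since $\sigma$ is an involution, it is enough to show that it acts by $-1$ on the outer terms. As $X\simeq S^2$, the last term is a sum of subspaces of the spaces
$$H^3(Z\times X)=H^3(Z)\oplus\big(H^1(Z)\otimes H^2(X)\big).$$
On each of these $\sigma=-1$, because $\sigma$ preserves $Z$, has derivative $-1$ there, and acts trivially on $X$.

The first term is $H^3(T^7,\bigcup Z)^\Gamma$. On the tangent space of $Z$, the maps $\beta$ and $\gamma$ act by $\operatorname{diag}(1,-1,-1)$ and $\operatorname{diag}(-1,1,-1)$, so $H^2(Z)^\Gamma=0$. Hence the first term injects into $H^3(T^7)$, where $\sigma=-1$.
\end{proof}

\begin{Lem}\label{metric}
Let $K$ be a compact subset of the smooth part of $T^7/\Gamma$. There are torsion-free structures $\tilde\varphi_t$ on $M$, with $\sigma^*\tilde\varphi_t=-\tilde\varphi_t$, which converge smoothly to $\varphi_{\rm flat}$ near $K$ as $t\to0$.
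\end{Lem}

\begin{proof}
This is Joyce's generalized Kummer construction (\cite{j1}, \cite[Chapter 11]{j2}; see also \cite[\S2]{dpw}). We recall enough of it to check the symmetry and the convergence.

Take the neighborhoods $Z\times B^4$ small enough to miss $K$. In each of them, replace $\omega_1$ by the Eguchi--Hanson form of scale $t$ on $X$, with its radial K\"ahler potential cut off to the flat one across a fixed annulus. This gives a closed $G_2$ structure $\varphi_t$ on $M$. The same replacement in the $4$-form of \eqref{forms} gives a closed $4$-form $\psi_t$. The $3$-form $\chi_t=\varphi_t-*\psi_t$ is supported in the annuli, and is $O(t^4)$ with all derivatives. The involution $\sigma$ reverses $\varphi_t$ and $\chi_t$.

By \cite[Theorem 11.6.1 and \S11.8]{j2}, for small $t$ there is a smooth torsion-free structure $\tilde\varphi_t=\varphi_t+d\eta$ with $\|d\eta\|_{C^0}=O(t^{1/2})$. The form $\eta$ is the limit of the iteration
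\begin{equation}\label{iteration}
\eta_0=0,\qquad\Delta\eta_{j+1}=d^*\Big(\big(1+\tfrac13\langle d\eta_j,\varphi_t\rangle\big)\chi_t\Big)+*\,dQ(d\eta_j).
\end{equation}
Here $Q(\zeta)=O(|\zeta|^2)$ is, up to sign, the nonlinear part of the $4$-form of $\varphi_t+\zeta$. The map $\sigma$ is an orientation reversing isometry, and $Q(-\sigma^*\zeta)=\sigma^*Q(\zeta)$. So $\sigma^*d\eta_j=-d\eta_j$ by induction, and $\sigma^*\tilde\varphi_t=-\tilde\varphi_t$.

Near $K$ we have $\varphi_t=\varphi_{\rm flat}$ and $\chi_t=0$. There $\zeta=d\eta$ satisfies $\Delta\zeta=d*dQ(\zeta)$, by \eqref{iteration}. This is a system in divergence form whose coefficients tend uniformly to those of the flat Laplacian. Since $\zeta\to0$ in $C^0$, interior $W^{1,p}$ and Schauder estimates give $\zeta\to0$ in $C^\infty$ near $K$. (For sharper global estimates see \cite{p}.)
\end{proof}

\begin{Thm}\label{example}
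Let $M$ be the compact manifold constructed above. For every $\delta>0$ there is a nonempty open subset of the moduli space of torsion-free $G_2$ structures on $M$, each member of which has the following properties.
\begin{itemize}
\item[(a)] Its holonomy group is $G_2$.
\item[(b)] An open subset of $M$, of volume at least $(1-\delta)\Vol(M)$, is foliated by embedded associative $3$-tori of uniformly bounded volume and curvature.
\item[(c)] Each of these tori is obstructed, with $\dim\ker D=\dim\operatorname{coker}D=4$.
\end{itemize}
In particular, generic holonomy $G_2$ metrics satisfy neither the conclusion of Theorem \ref{main}\emph{(a)} nor that of Theorem \ref{finite} in general.
\end{Thm}

\begin{proof}
A torsion-free structure on a closed manifold with finite fundamental group has holonomy $G_2$ \cite[Proposition 10.2.2]{j2}. So (a) follows from Lemma \ref{topology}.

The map $w=(\operatorname{Im}z_1,\operatorname{Im}z_2,\operatorname{Im}z_3,\theta)$ fibers $T^7$ over $(\R/\Z)^4$. Its fibers are flat associative tori $Y=\R^3/2\Z^3$, with coordinates $x=\operatorname{Re}z$. The group $\Gamma$ acts effectively on the base by changes of sign, hence freely outside a closed null set. So we can choose finitely many closed balls $B$ whose $\Gamma$-translates are all disjoint and cover more than $1-\delta/2$ of the base. The sets $Y\times B$ embed disjointly in the smooth part of $T^7/\Gamma$. On each of them $\sigma$ acts as $\sigma\alpha$ does, that is, by $\tau(x,w)=(-x,w)$.

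Apply Lemma \ref{metric} with $K$ the union of these sets, and choose slightly smaller balls $B'$. Fix $t$ so small that $\tilde\varphi_t$ is within the neighborhood of $\varphi_{\rm flat}$ required by Lemma \ref{tori} on each $Y\times B$. By Lemmas \ref{persist} and \ref{topology}, every $\varphi'$ close to $\tilde\varphi_t$ in its slice $\CS$ is reversed by $\sigma$, so Lemma \ref{tori} applies to $\varphi'$ as well. These $\varphi'$ fill a neighborhood in the moduli space.

This gives the foliation and (c). The tori lie in a compact family, so their volume and curvature are bounded. The volume estimate in (b) holds for small $t$ and $\varphi'$ close to $\tilde\varphi_t$, because the embeddings of Lemma \ref{tori} approach the inclusions and $\Vol(M,\tilde\varphi_t)\to\Vol(T^7/\Gamma)$.
\end{proof}

\end{document}
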